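\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\DD{\mathcal{D}}
\newcommand\GG{\mathcal{G}}
\newcommand\MM{\mathcal{M}}
\newcommand\Flow{\mathbf{F}}
\newcommand\Per{\mathrm{Per}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Pointwise periodic flows on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{foliation by circles, function of periods, graph manifold, round handle}
\subjclass{37C10, 57R30, 57K30}

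\begin{abstract}
Consider a smooth flow all of whose orbits are circles. On a non-compact manifold its periods can be locally unbounded, so the flow need not come from a circle action. We study which open manifolds carry such flows. The interior of a compact orientable irreducible $3$-manifold with non-empty boundary is shown to carry one if and only if this manifold is a ball or a graph manifold. In particular, there is none on an open handlebody of genus two or on the complement of a hyperbolic knot. In contrast, every open manifold of dimension at least $4$ carries one.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a connected $C^\infty$ manifold of dimension $n$ without boundary, and let $\Flow$ be a $C^\infty$ flow on $M$ with generator $F$ and set of singular points $\Sigma$. We write $o_x$ for the orbit of $x$, and $\Per(x)$ for its least period when it is periodic. Call the flow \emph{pointwise periodic} if $\Sigma=\varnothing$ and all orbits are periodic. Up to a change of time, this is the same as an oriented smooth foliation by circles.

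S.~Maksymenko~\cite{Maks} studies orbit preserving maps by means of the \emph{shift map}, which sends a function $\alpha$ to the map $x\mapsto\Flow(x,\alpha(x))$. If $\Sigma$ is nowhere dense, then the kernel of the shift map either vanishes or is generated by one positive function, and in the second case the orbits are those of a circle action~\cite[\S3]{Maks}. Periodicity of all regular orbits does not force the second case, since $\Per$ can be locally unbounded. This is the main difficulty in the gluing theorems of~\cite{Maks}. Circle actions restrict the topology of $M$ severely, so one is led to ask: \emph{which restrictions remain if we only know that the orbits are periodic?}

On a compact $3$-manifold all of them remain, since by D.~B.~A.~Epstein~\cite{Ep} the periods are bounded. Boundedness fails on compact manifolds of higher dimension~\cite{Su,EV}, and already on non-compact $3$-manifolds~\cite{Ep}. E.~Vogt~\cite{V89} even constructed $C^1$ foliations by circles of $\RR^3$ and of other punctured $3$-manifolds; see also~\cite{V93}.

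This paper treats \emph{open} manifolds, that is, connected non-compact ones without boundary. Our main results (Theorems~\ref{th:three} and~\ref{th:high}) are as follows.
\begin{itemize}
\item \emph{The interior of a compact orientable irreducible $3$-manifold $W$ with $\partial W\ne\varnothing$ carries a pointwise periodic flow if and only if $W$ is a ball or a graph manifold.}
\item \emph{Every open manifold of dimension at least $4$ carries a pointwise periodic flow.}
\end{itemize}
The central point is the ``only if'' part of the first statement. It assumes nothing about the set where the periods are unbounded. We know of no earlier example of an open $3$-manifold that has no pointwise periodic flow.

The obstruction is obtained by transfinite induction along Epstein's hierarchy of bad sets. Each step glues in a Seifert fibered set. If its fibers are essential, the fundamental group is controlled by malnormality. If they are null-homotopic, it is controlled by a count of $L^2$-Betti numbers. The existence statements rest on the fact that \emph{any} non-singular flow can be conjugated so that it extends smoothly, by closed orbits, over a prescribed round part of the boundary (Theorem~\ref{th:ext}).

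\begin{remark}
The arguments of \S\ref{sec:periods} are local versions of those of Epstein~\cite{Ep} and N.~Weaver~\cite{We}, developed further in~\cite{EMS,V02}. We give proofs because our bad sets are not compact. In \S\ref{sec:ext} we use M.~Gromov's corrugations~\cite{Gr} and the twisting that underlies Epstein's example. We also use the idea, due to P.~Berger, N.~Gourmelon and M.~Helfter~\cite{BGH}, of making a map exponentially small by conjugation before realizing it with a slow drift. Round handles, and the trading of ordinary handles for round ones, go back to D.~Asimov~\cite{As}. Graph manifolds also give the answer in J.~Morgan's theorem~\cite{Mo} on non-singular Morse--Smale flows.
\end{remark}

\begin{remark}
We do not classify all open $3$-manifolds with pointwise periodic flows. Reducible manifolds behave differently (Example~\ref{ex:punct}), and we leave open the case of wild ones such as the Whitehead manifold.
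\end{remark}

\subsection{Structure of the paper}
Known facts are collected in \S\ref{sec:prelim}. In \S\ref{sec:periods} we study the function of periods in dimension $3$. In \S\ref{sec:main} we state the main results and prove the obstruction. The extension theorem is proved in \S\ref{sec:ext} and is used in \S\ref{sec:handles} to construct flows. Examples with singular points are given in \S\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}
A \emph{graph manifold} is a compact orientable $3$-manifold that can be cut along disjoint tori into Seifert fibered pieces. In \S\S\ref{sec:field}--\ref{sec:elem}, $W$ is a compact connected orientable irreducible $3$-manifold with non-empty boundary which is not a ball. We put $M=\Int W$ and $\Gamma=\pi_1M$.

\subsection{Homology over a skew field}\label{sec:field}
The group $\Gamma$ is non-trivial and locally indicable~\cite{Ho}, and in particular torsion-free. Hence it satisfies the strong Atiyah conjecture~\cite{JL}. This means that $\mathbb{Q}\Gamma$ embeds in a skew field $\DD$ such that the $L^2$-Betti numbers are the dimensions of homology with local coefficients in $\DD$, see~\cite[Ch.~10]{Lu}. For $U\subset M$ we abbreviate $H_k(U;\DD)$ to $H_k(U)$. By J.~Lott and W.~L\"uck~\cite[Th.~0.1]{LL},
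\begin{equation}\label{eq:LL}
H_2(M)=0,\qquad \dim H_1(M)=-\chi(W).
\end{equation}

For a connected open set $U\subset M$ let $\Gamma_U$ be the image of $\pi_1U$ in $\Gamma$, defined up to conjugation. Call $U$ \emph{essential} if $\Gamma_U\neq1$. Since $g-1$ is invertible in $\DD$ for $g\ne1$, the dimension of $H_0(U)$ is $0$ if $U$ is essential and $1$ otherwise.

Suppose a connected open set $P\subset M$ has a locally free circle action. The quotient $S$ is a non-compact surface. If the fiber $f$ is non-trivial in $\Gamma$, then $H_*(P)=0$. Indeed, $f$ acts on the chain complex by a map homotopic to the identity, while $f-1$ is invertible. If $f=1$, then the exceptional fibers are also trivial in $\Gamma$, and the coefficients descend to $S$. The Gysin sequence then gives
\begin{equation}\label{eq:Gysin}
H_2(P)\cong H_1(S),\qquad 0\to H_0(S)\to H_1(P)\to H_1(S)\to0 .
\end{equation}
These maps are natural with respect to invariant open subsets. The image of $H_0(S)$ is spanned by the class of a fiber.

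\subsection{Elementary subgroups}\label{sec:elem}
Suppose that $\partial W$ consists of tori and $W$ is not a graph manifold. By geometrization, $W$ has a hyperbolic piece. Then $\Gamma$ is hyperbolic relative to a family of proper subgroups, namely the groups of the maximal graph submanifolds and of certain tori, see~\cite{Da} and~\cite[\S7.2]{AFW}. Let $\MM$ consist of the conjugates of these subgroups and of the maximal cyclic subgroups not contained in such a conjugate. As $\Gamma$ is torsion-free, the results of~\cite{Os1,Os2} give the following.
\begin{enumerate}
\item[(M)] \emph{Every non-trivial element of $\Gamma$ lies in exactly one member of $\MM$, each member is its own normalizer, and $\Gamma\notin\MM$.}
\end{enumerate}
Call a subgroup \emph{elementary} if it lies in a member of $\MM$. By (M), locally cyclic subgroups, subgroups with non-trivial center, and directed unions of elementary subgroups are elementary.

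\subsection{Round handles}
A \emph{round $j$-handle} of dimension $n$ is $S^1\times D^j\times D^{n-1-j}$, attached along $S^1\times\partial D^j\times D^{n-1-j}$. For $j=0$, attaching it means taking a disjoint union. The product of a handle, or of a round handle, with $D^a\times D^b$ is again a handle of the same kind if $\partial D^a$ is included in the attaching region. Its index increases by $a$.

\section{Function of periods}\label{sec:periods}
In this section $M$ is an orientable open $3$-manifold with a pointwise periodic flow.

\subsection{Sets with bounded periods}
\begin{lemma}\label{lm:local}
Suppose that an orbit $o$ is a limit of other orbits with bounded periods. Let $h$ be its first return map on a transversal disc centered at $0\in o$, and put $A=Dh(0)$. Then one of the following holds.
\begin{itemize}
\item The eigenvalues of $A$ are positive; we put $r=1$.
\item The eigenvalues of $A$ are negative; we put $r=2$.
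\item The eigenvalues of $A$ are not real, and $A$ has finite order $r\geq3$.
\end{itemize}
For every $T$, each other orbit of period at most $T$ that passes close enough to $o$ closes up after exactly $r$ returns.
\end{lemma}
\begin{proof}
Such orbits give fixed points of $h^m$, where $m$ depends only on $T$. For large $T$ they accumulate at $0$, so $A^m$ has eigenvalue $1$. Since $\det A>0$, the trichotomy follows. For $0<j<r$ the matrix $A^j-I$ is invertible, so $0$ is an isolated fixed point of $h^j$. Put $g=h^r$. As $x\to0$,
\[
g^m(x)-x=\sum_{j<m}\bigl(g^j(g(x))-g^j(x)\bigr)=\Bigl(\sum_{j<m}A^{rj}+o(1)\Bigr)(g(x)-x).
\]
The matrix $\sum A^{rj}$ is invertible, so near $0$ the equality $g^m(x)=x$ implies $g(x)=x$.
\end{proof}

\begin{lemma}\label{lm:seifert}
Let $X$ be an invariant closed subset of an invariant open set $N\subset M$. Suppose that $X$ has no isolated orbit and $\Per|_X$ is locally bounded. Then some open neighbourhood $P\subset N$ of $X$ has a smooth locally free circle action whose oriented orbits on $X$ are those of $F$.
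\end{lemma}
\begin{proof}
We alter the germ of $F$ along $X$ without changing its values on $X$. Let $D$ be a small transversal disc and $\beta:D\to[0,1]$ a bump function. Let $g$ be a map, defined near $D\cap X$, which fixes $D\cap X$ pointwise and whose derivative there has no eigenvalue in $(-\infty,0]$. Then the maps $g_t=\id+t\beta\cdot(g-\id)$, $0\le t\le 1$, are embeddings near $D\cap X$. By inserting this isotopy into a thin flow box over $D$, we compose the holonomy through $D$ with $g_1$. The field does not change on the segments of the box that pass through fixed points of $g$.

Lemma~\ref{lm:local} applies to every orbit of $X$. It shows that the orbits with $r>1$ form a locally finite family. For such an orbit put $R=A$ if $r\geq3$ and $R=-I$ if $r=2$, and let $\psi=\sum_{j<r}R^{-j}h^j$. Then $D\psi(0)$ is invertible and $\psi h=R\psi$ on $X$. So $h'=\psi^{-1}R\psi$ has order $r$ and agrees with $h$ on $X$. The modification with $g=h'h^{-1}$ makes the holonomy of this orbit periodic.

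Cover the rest of $X$ by the orbits through a locally finite family of small discs $D$. We choose them so that the first return map $h$ is the identity on $D\cap X$ and $Dh$ has positive eigenvalues there. Perform the modifications with $g=h^{-1}$ one after another, where $\beta=1$ on smaller discs whose orbits still cover. Orbits that were closed by earlier steps pass through fixed points of $h$ and are not disturbed.

In the end every orbit of $X$ has finite holonomy. The nearby orbits then fill an open set $P$, on which a change of time gives the required action.
\end{proof}

\begin{definition}
A compact set is \emph{sectioned} if on some neighbourhood of it there is a smooth map $f$ to $\RR/\ZZ$ with $Ff>0$.
\end{definition}

A compact Seifert manifold with oriented fibers and non-empty boundary fibers over the circle transversally to its Seifert fibers. So by Lemma~\ref{lm:seifert}, \emph{every compact connected invariant set with bounded periods is sectioned}; for a single orbit this is obvious. Moreover, \emph{a compact set is sectioned if all its components are}. Indeed, it then splits into finitely many disjoint compact open subsets, each lying in the domain of one map $f$.

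\begin{lemma}\label{lm:propagate}
Let $Z$ be a closed invariant set and $V$ a sectioned compact set. Suppose that $\Per|_Z$ is bounded near $Z\cap\partial V$. Then $\Per$ is bounded on the set of all $x\in Z\cap V$ whose component in $Z$ is not contained in $\Int V$.
\end{lemma}
\begin{proof}
The union $Z_0$ of the orbits of $Z$ that meet $\partial V$ is compact and has bounded periods. So we may assume that $x\notin Z_0$, and then $o_x\subset\Int V$. Let $Z_1$ be the compact union of the orbits of $Z$ contained in $V$, and let $\Lambda$ be the component of $x$ in $Z_1$.

The set $Z_1\setminus Z_0=(Z\cap\Int V)\setminus Z_0$ is open in $Z$. If $\Lambda$ missed $Z_0$, it would lie in a compact open subset of $Z$ contained in $\Int V$, contrary to the choice of $x$. So $\Lambda$ meets $\partial V$.

Define the \emph{degree} of an orbit in $Z_1$ as the degree of $f$ on it. The ratio of degree and period is bounded above and below by positive constants. Let $\Lambda_k$ be the set of points of $\Lambda$ that are limits of points on \emph{other} orbits of $\Lambda$ of degree $k$. It is closed and invariant. By Lemma~\ref{lm:local}, if $y\in\Lambda_k$ then $k=r\deg o_y$, where $r$ depends only on $o_y$. Hence the sets $\Lambda_k$ are pairwise disjoint. An orbit of $\Lambda$ outside their union is isolated among the orbits of its degree, so there are only countably many such orbits.

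By Sierpi\'nski's theorem, a continuum has no non-trivial partition into countably many closed sets. Since $\Lambda$ is not a single orbit, $\Lambda=\Lambda_k$ for some $k$. Thus $\deg o_x\le k$. Also, orbits of degree $k$ accumulate at a point of $Z\cap\partial V$, so $k$ is bounded independently of $x$.
\end{proof}

\subsection{Bad sets}
Following~\cite{Ep}, put $B_0=M$. Let $B_{\alpha+1}$ be the set of points of $B_\alpha$ near which $\Per|_{B_\alpha}$ is unbounded, and take intersections at limit ordinals. These sets are closed and invariant. The sets $\{\Per\le T\}$ are closed, so by Baire's theorem $B_{\alpha+1}\ne B_\alpha$ unless $B_\alpha=\varnothing$. Hence $B_\alpha=\varnothing$ for some $\alpha$.

\begin{lemma}\label{lm:nocompact}
No $B_\alpha$ has a compact component.
\end{lemma}
\begin{proof}
Let $\alpha$ be the least ordinal for which this fails. Then $\alpha\geq1$, and $B_\alpha$ has a non-empty compact open subset $Y$. Put $Y_\gamma=Y\cap B_\gamma$ for $\gamma\geq\alpha$.

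We first show that $Y$ is sectioned. Let $\gamma\geq\alpha$ be the least ordinal for which $Y_\gamma$ is sectioned, and suppose that $\gamma>\alpha$. Choose a sectioned compact neighbourhood $V$ of $Y_\gamma$. If $\gamma$ is a limit ordinal, then some earlier $Y_\delta$ lies in $V$, which is impossible. So $\gamma=\delta+1$, and $\Per|_{Y_\delta}$ is bounded near $Y_\delta\setminus\Int V$. By Lemma~\ref{lm:propagate}, each component of $Y_\delta$ either lies in $V$ or has bounded periods. In both cases it is sectioned. Hence $Y_\delta$ is sectioned, a contradiction.

Now choose a sectioned compact neighbourhood $V$ of $Y$ with $V\cap B_\alpha=Y$. If $\alpha$ is a limit ordinal, then $B_\delta\cap\partial V=\varnothing$ for some $\delta<\alpha$. Then $B_\delta\cap V$ is a non-empty compact open subset of $B_\delta$, contrary to the choice of $\alpha$. If $\alpha=\delta+1$, then no component of $B_\delta$ is contained in $V$. Lemma~\ref{lm:propagate} shows that $\Per$ is bounded on $B_\delta\cap V$, which contradicts $Y\subset B_{\delta+1}$.
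\end{proof}

\section{Main results}\label{sec:main}
\begin{theorem}\label{th:three}
Let $W$ be a compact connected orientable irreducible $3$-manifold with non-empty boundary. Then $\Int W$ carries a pointwise periodic $C^\infty$ flow if and only if $W$ is a ball or a graph manifold.
\end{theorem}

\begin{theorem}\label{th:high}
Every open manifold of dimension $n\geq4$ carries a pointwise periodic $C^\infty$ flow.
\end{theorem}

The existence statements are proved in \S\ref{sec:handles}. Here we prove the necessity in Theorem~\ref{th:three}. Assume that $W$ is not a ball and that $M=\Int W$ has a pointwise periodic flow. We use the notation of \S\ref{sec:prelim} and put $N_\alpha=M\setminus B_\alpha$.

\begin{lemma}\label{lm:induction}
For every ordinal $\alpha$ and every component $U$ of $N_\alpha$ the following statements hold.
\begin{enumerate}
\item[\rm(a)] $H_2(U)=0$.
\item[\rm(b)] $\dim H_1(U)\le\dim H_0(U)$.
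\item[\rm(c)] If $\partial W$ consists of tori and $W$ is not a graph manifold, then $\Gamma_U$ is elementary.
\end{enumerate}
\end{lemma}

Granting this lemma, take $\alpha$ with $N_\alpha=M$. Since $M$ is essential, (b) and~\eqref{eq:LL} give $\chi(W)=0$. As $\partial W$ contains no sphere, it consists of tori. If $W$ were not a graph manifold, then $\Gamma$ would be elementary by (c), contrary to (M). This proves the necessity modulo Lemma~\ref{lm:induction}.

\subsection{Seifert fibered subsets}
\begin{lemma}\label{lm:cyclic}
Let $P\subset M$ be a connected open set with a locally free circle action. Then $\Gamma_P$ has non-trivial center or is locally cyclic.
\end{lemma}
\begin{proof}
The fiber is central in $\Gamma_P$, so we may assume that it is trivial in $\Gamma$. Let $S_0$ be a compact connected subsurface of the base that avoids the exceptional points, and let $P_0$ be its preimage. The groups $\Gamma_{P_0}$ exhaust $\Gamma_P$, so it suffices to show that $\Gamma_{P_0}$ is cyclic.

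Every vertical torus in $P_0$ is compressible in $M$. Hence it bounds a solid torus or lies in a ball, and in either case it separates $M$. It follows that $S_0$ is planar and that different boundary tori of $P_0$ bound different components of $M\setminus P_0$.

Suppose a boundary torus has non-trivial image in $\Gamma$. Then it bounds a solid torus whose core has infinite order in $\Gamma$, so the fiber is its meridian. If this solid torus contains $P_0$, then $\Gamma_{P_0}$ is cyclic. Otherwise it lies outside $P_0$. There cannot be two such outside solid tori. Indeed, their meridian discs, joined by a vertical annulus, would form a non-separating sphere.

So we may assume that all boundary tori but one have trivial image in $\Gamma$. These tori generate $\pi_1P_0$, whence $\Gamma_{P_0}=1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:induction}}
(a) A class in $H_2(U)$ is supported in a compact $3$-dimensional submanifold $K\subset U$. By Lemma~\ref{lm:nocompact}, the relatively compact components of $M\setminus K$ miss $B_\alpha$, so we may add them to $K$. Then $M$ is obtained from $K$, up to homotopy, by attaching cells of dimension at most $2$. Thus $H_3(M,K)=0$, and $H_2(K)$ injects into $H_2(M)=0$.

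\smallskip
We prove (b) and (c) by transfinite induction. We have $N_0=\varnothing$. At a limit ordinal, a component is a directed union of components of earlier sets $N_\alpha$, and both properties pass to such unions.

Let $U$ be a component of $N_{\alpha+1}$. By Lemma~\ref{lm:nocompact} the set $X=U\cap B_\alpha$ has no isolated orbit. So Lemma~\ref{lm:seifert} gives a Seifert fibered open neighbourhood $P\subset U$ of $X$. Put $N=U\setminus X$. Then $U=N\cup P$, and $N\cap P=P\setminus X$ is a union of fibers.

Form the connected graph $\GG$ whose vertices $v$ are the components of $N$ and of $P$, and whose edges $e$ are the components of $N\cap P$. The components of $N$ are components of $N_\alpha$. Let
\[
i_k:\bigoplus_eH_k(e)\longrightarrow\bigoplus_vH_k(v)
\]
be the maps in the Mayer--Vietoris sequence. By (a), $i_2$ is surjective and $i_1$ is injective, and there is an exact sequence
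\begin{equation}\label{eq:MV}
0\to\coker i_1\to H_1(U)\to\ker i_0\to0 .
\end{equation}

For a component $v$ of $N$ put $L_v=H_1(v)$. For a component $v$ of $P$ let $L_v\subset H_1(v)$ be the span of the fiber class. By the induction hypothesis and \S\ref{sec:field}, $L_v=0$ if $v$ is essential, and $\dim L_v\le1$ otherwise. By~\eqref{eq:Gysin}, the fiber class $f_e\in H_1(e)$ of an inessential edge is non-zero. So $i_1$ restricts to an \emph{injective} map
\[
\phi:\bigoplus_{e\ \text{inessential}}\DD f_e\longrightarrow\bigoplus_vL_v .
\]
Comparing dimensions, we obtain the following inequality.
\begin{enumerate}
\item[$(*)$] \emph{A finite set of inessential edges has at most as many elements as there are inessential vertices incident to it.}
\end{enumerate}

(b) Let $v$ be a component of $P$ with null-homotopic fibers and base $S$. By~\eqref{eq:Gysin}, surjectivity of $i_2$ means that $H_1(S)$ is spanned by classes coming from the bases of the edges. Using~\eqref{eq:Gysin} again, $H_1(v)$ is spanned by $L_v$ and the images of the spaces $H_1(e)$. For the other components of $P$ we have $H_1(v)=0$. Therefore $\coker i_1$ is a quotient of $\coker\phi$.

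Let $\GG'\subset\GG$ be a finite connected subgraph with $m_0$ inessential vertices and $m_1$ inessential edges. Denote by $\phi'$ and $i_0'$ the corresponding maps for $\GG'$. Then
\[
\dim\coker\phi'\le m_0-m_1,\qquad \dim\ker i_0'=m_1-m_0+\dim\coker i_0' .
\]
So the sum of these two dimensions is at most $\dim\coker i_0'$. The space $\coker i_0'$ is $H_0$ of the connected space glued from the vertices and edges of $\GG'$. For all large $\GG'$ its dimension equals $\dim H_0(U)$. Passing to the direct limit over $\GG'$, we get
\[
\dim\coker\phi+\dim\ker i_0\le\dim H_0(U).
\]
Now (b) follows from~\eqref{eq:MV}.

(c) All groups $\Gamma_v$ are elementary, by the induction hypothesis and Lemma~\ref{lm:cyclic}. The essential vertices and edges form a subgraph of $\GG$. Call its components \emph{clusters}.

In the universal cover of $M$, each lift of an essential vertex has a non-trivial elementary stabilizer, which lies in a unique member of $\MM$. Two lifts that share a lift of an essential edge determine the same member. So a lift of a cluster determines one member of $\MM$. The stabilizer of this lift normalizes that member, and by (M) is contained in it. Thus each cluster has elementary image in $\Gamma$.

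Collapse every cluster to a vertex. Consider a finite connected subgraph of the resulting graph with $c$ clusters, $m_0$ other vertices and $m_1$ edges. Its first Betti number is $m_1-m_0-c+1$, and $m_1\le m_0$ by $(*)$. Hence there are only two possibilities. Either the collapsed graph is a tree containing exactly one cluster, or it contains no cluster and has at most one cycle. By van Kampen's theorem, $\Gamma_U$ is the image of the cluster in the first case and is cyclic in the second. So it is elementary. \qed

\section{Extension of flows to the boundary}\label{sec:ext}
Let $L=S^1\times L'$, where $L'$ is a closed manifold, and let $\theta$ be the coordinate on $S^1$. For $q\geq1$ put
\[
Q=L\times\RR^q\times\RR,\qquad E=L\times D^q,\qquad Z=L\times\{0\}\times(0,\infty).
\]
Denote the points of $Q$ by $(x,\mu,s)$, and let $n=\dim Q$. A diffeomorphism of $Q$ is \emph{admissible} if its support lies in $\{|\mu|<2,\ s>0\}$.

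\begin{theorem}\label{th:ext}
Let $F$ be a non-singular vector field on $Q$. Then there is an admissible diffeomorphism $\Phi$ such that, on $E\times[1,\infty)$, the field $\Phi^*F$ is a positive multiple of $\partial_\theta+Y$, where $Y$ and each of its derivatives are $O(e^{-ms})$ for every $m$.
\end{theorem}

The first step is the following lemma, proved in \S\ref{sec:position}.

\begin{lemma}\label{lm:position}
After pulling $F$ back by an admissible diffeomorphism, we have $Fs>0$ on $Z\cap\{s\geq1\}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:ext}}
By Lemma~\ref{lm:position} we may rescale $F$ so that $Fs=1$ on a neighbourhood $O\subset\{|\mu|<2\}$ of $Z\cap\{s\geq1\}$. Let $Z_s=L\times\{0\}\times\{s\}$.

Choose numbers $1=s_0<s_1<\cdots$ tending to infinity, and open tubular neighbourhoods $\kappa_j:L\times\RR^q\to\{s=s_j\}$ of $Z_{s_j}$. If the neighbourhoods are thin and the steps $s_{j+1}-s_j$ are then small enough, the following holds. The flow carries the image of $\kappa_j$ to the level $s_{j+1}$ inside $O$, and the points that arrive at $Z_{s_{j+1}}$ form the graph of a map $a:L\to\RR^q$ in the chart $\kappa_j$.

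\emph{Step 1.} We construct a level preserving embedding $\Psi:E\times[1,\infty)\to O$ with $\Psi^*F=\partial_s+Y_s$. The field $Y_s$ will vanish on fixed neighbourhoods of the points $s_j$, and on $[s_j,s_{j+1}]$ it will satisfy
\begin{equation}\label{eq:block}
Y_s=T_j\,c_j(s)\,\mu\partial_\mu+O(e^{-T_j}).
\end{equation}
Here $\mu\partial_\mu$ is the radial field on $D^q$ and $c_j$ is a fixed function. The number $T_j$ can be taken arbitrarily large once the earlier ones have been chosen. The error term is meant in every $C^k$ norm in $(x,\mu,s)$, with constants independent of $T_j$.

By means of $\kappa_j$ and the flow, identify a part of $O$ with $L\times\RR^q\times[s_j,s_{j+1}]$, so that $F=\partial_s$. Then $\Psi$ is given by a path of embeddings $\iota_s:E\to L\times\RR^q$, and $Y_s=-(D\iota_s)^{-1}\partial_s\iota_s$. Suppose the initial embedding $\iota$ is given and maps $L\times\{0\}$ onto itself. After composing $\kappa_j$ with a vector bundle automorphism covering a diffeomorphism of $L$, we have
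\[
\iota(x,\mu)=\bigl(x+O(|\mu|),\ \mu+O(|\mu|^2)\bigr).
\]
The points that arrive at $Z_{s_{j+1}}$ still form a graph, which we again denote by $a$. Let $\delta_\eta(x,\mu)=(x,\eta\mu)$. By Hadamard's lemma, the maps $\psi_\eta=\delta_\eta^{-1}\iota\,\delta_\eta$ extend to a smooth family of embeddings for $\eta\in[0,1]$, with $\psi_0=\id$.

Put $T=T_j$ and $\eta=e^{-T}$. We run through the following five paths on five consecutive subintervals inside $(s_j,s_{j+1})$. On each of them $b=b(s)$ is a fixed step function that goes smoothly from $0$ to $1$.
\[
\begin{array}{lll}
1) & \iota\circ\delta_{e^{-Tb}}, & Y_s=Tb'\mu\partial_\mu;\\[1mm]
2) & \delta_\eta\circ\psi_{(1-b)\eta}, & Y_s=O(\eta);\\[1mm]
3) & (x,\ e^{T(2b-1)}\mu), & Y_s=-2Tb'\mu\partial_\mu;\\[1mm]
4) & (x,\ e^{T}\mu+b\,a(x)), & Y_s=-\eta\, b'a(x)\partial_\mu;\\[1mm]
5) & (x,\ e^{T(1-2b)}\mu+a(x)),\qquad & Y_s=2Tb'\mu\partial_\mu.
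\end{array}
\]
This gives~\eqref{eq:block}. The final embedding maps $L\times\{0\}$ onto $Z_{s_{j+1}}$. For large $T$ its image lies in that of $\kappa_{j+1}$, so the construction can be continued. For $j=0$ we start with $\delta_\eps$ for a small $\eps$.

\emph{Step 2.} Let $R_t$ be the rotation of $S^1$ by $t$, and let $\Theta(s)$ be a function with $\Theta'=1/\sigma>0$. Replace $\Psi(x,\mu,s)$ by $\Psi(R_{-\Theta(s)}x,\mu,s)$. Then $\Psi^*F$ becomes a positive multiple of $\partial_\theta+Y$, where
\[
Y=\sigma\partial_s+\sigma\,(R_{\Theta})_*Y_s .
\]
Let $\sigma=T_j^{-2}$ on the five subintervals of $[s_j,s_{j+1}]$. Near the points $s_j$, where $Y_s=0$, let $\sigma$ pass by fixed cutoff functions to very small constants chosen in advance.

The first term of~\eqref{eq:block} is invariant under rotations. Hence the $C^j$ norm of $\sigma(R_\Theta)_*Y_s$ on $E\times[s_j,s_{j+1}]$ is $O(T_j^{-1}+T_j^{2j}e^{-T_j})$. Choosing the $T_j$ successively, we can make the $C^j$ norm of $Y$ on this set less than $e^{-js_{j+1}}$. This gives the required decay.

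Finally, $\Psi$ is an isotopy of embeddings of the compact manifold $E$ into $\{|\mu|<2\}$. It extends to $s\le1$ so as to be the inclusion for $s\le1/2$. By the isotopy extension theorem it is the restriction of an admissible diffeomorphism. \qed

\subsection{Proof of Lemma~\ref{lm:position}}\label{sec:position}
After each change we again denote the pulled back field by $F$. Call $p\in Z$ an \emph{up point} if $F(p)$ is a positive multiple of $\partial_s$, and a \emph{down point} if it is a negative multiple. Call $p$ \emph{good} if $F\mu(p)\neq0$ or $Fs(p)>0$. Below, $\chi$ is a bump function on $\RR^q$ which equals $1$ near $0$ and is supported in the unit ball, and $p=(x,0,s)$.

If a compact set $C\subset Z$ consists of good points, then we can achieve $Fs>0$ on $C$ by pushing $F$ forward by the \emph{shear}
\[
(x,\mu,s)\longmapsto\bigl(x,\ \mu,\ s+\lambda\,\beta(p)\,\chi(\mu/\eps)\,\langle\mu,F\mu(p)\rangle\bigr).
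\]
Here $\beta\geq0$ is a bump function equal to $1$ on $C$, $\lambda$ is large, and $\eps$ is then small. On $Z$ the shear only adds $\lambda\beta|F\mu|^2\partial_s$ to $F$. In particular, it does not decrease $Fs$ and does not change the up and down points.

\begin{claim}\label{cl:corr}
Let $C\subset Z$ be closed in $Q$ and contain no down points. Then an admissible change achieves $Fs>0$ on $C$ and keeps the sets of up and down points.
\end{claim}
\begin{proof}
The points of $C$ at which the $L$-component of $F$ vanishes are good. By a locally finite sequence of shears we get $Fs>0$ on a closed neighbourhood $C_0$ of this set. Cover the rest of $C$ by a locally finite family of compact sets $C_1,C_2,\ldots$ We require that $C_i$ lies in the interior of a compact set $O_i\subset Z$ on which $F\xi\ne0$ for some local coordinate $\xi$ of $L$. All changes below preserve $x$ and are as $C^0$-small as we wish. So these inequalities persist, and $O_i$ never contains an up or down point.

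Suppose that $Fs>0$ on $C'=C_0\cup\dots\cup C_{i-1}$. Take bump functions $a,\beta\geq0$ supported in $O_i$, with $\beta=1$ on $C_i$ and $a=1$ on the support of $\beta$. Put $u=F\mu_1/F\xi$ and
\[
g(p,t)=1-\frac{(\cos t-u(p))^2}{1/2+u(p)^2}.
\]
This function has mean zero in $t$. So $-\lambda\beta\,(F\xi)\,g$ has a primitive $B(p,t)$ which is periodic in $t$ and vanishes where $\beta$ does. For large $k$ the map
\[
\Phi(x,\mu,s)=\Bigl(x,\ \ \mu+\tfrac1k\chi(\mu)\,a(p)\sin(k\xi)\,e_1,\ \ s+\tfrac1k\chi(\mu)\,B(p,k\xi)\Bigr)
\]
is an admissible diffeomorphism, since it is $C^1$-close to the identity on each slice $x=\mathrm{const}$. On $O_i$, with $t=k\xi$, we have
\begin{align*}
(\Phi^*F)\mu_1&=(F\xi)(u-a\cos t)+O(1/k),\\
(\Phi^*F)s&=Fs+\lambda\beta\,(F\xi)^2g+O(1/k).
\end{align*}
Where the main term of the first expression vanishes, the main term of the second equals $Fs+\lambda\beta(F\xi)^2$. For large $\lambda$ this is positive on $(C'\cup C_i)\cap O_i$. By compactness, for large $k$ all points of this set are good for $\Phi^*F$. A shear now gives $Fs>0$ on $C'\cup C_i$. Since the family $(O_i)$ can be taken locally finite, these changes compose to an admissible diffeomorphism.
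\end{proof}

It remains to remove the down points from $Z\cap\{s\geq1\}$. Being parallel to $\partial_s$ is a condition of codimension $n-1$, and $\dim Z=n-q$. By the jet transversality theorem, after a small admissible change the up and down points with $s\geq1/2$ are isolated. If $q\geq2$ there are none, and we are done. So let $q=1$.

Join each down point with $s\geq1$ to $s=\infty$ by a ray in $Z$. We choose the rays disjoint, locally finite, and missing all other up and down points. Let $C$ be a union of disjoint thin closed tubes around these rays, each diffeomorphic to $D^{n-2}\times[0,\infty)$. Let $C'\subset\Int C$ be a union of thinner closed tubes that contain the rays in their interiors.

By Claim~\ref{cl:corr} applied to $-F$, we may assume that $Fs<0$ on $C$. Near $C$ write $F=(Fs)(\partial_s+v)$, where $v$ is tangent to the levels of $s$. The down points in $C$ are the zeros of $v$. The set $C$ retracts onto $C\setminus\Int C'$. So there is a nowhere vanishing field $w$ along $C$, tangent to the levels, with $w=v$ outside $C'$. The tubes are contractible and $n-1\geq2$, so there is a second such field $w'$, everywhere linearly independent of $w$.

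Let $\rho\geq0$ be a function on $Z$ which is supported in $\Int C$ and is large on $C'$. Put
\[
J(p,t)=\rho\cdot\bigl(-\tfrac12\sin2t\;w+\cos t\;w'\bigr).
\]
We claim that the vector
\[
v-\partial_tJ=v+\rho\,(\cos2t\;w+\sin t\;w')
\]
never vanishes on $C$. On $C'$ this holds because $\rho$ is large. Outside $C'$ we have $v=w$, so vanishing would force $\rho\sin t=0$, and then the coefficient of $w$ would be $1$ or $1+\rho$.

Choose a function $\eps(s)>0$ such that $\eps+|\eps'|$ is smaller than a prescribed positive continuous function of $s$, and let $\tau'=1/\eps$. With $y=(x,\mu)$ and the exponential map of a product metric, put
\[
\Phi(y,s)=\bigl(\exp_y\bigl(\eps(s)\,\chi(\mu)\,J(p,\tau(s))\bigr),\ s\bigr).
\]
This map is $C^1$-close to the identity on every level, so it is an admissible diffeomorphism. Along $Z$ we have $\partial_s\Phi=\partial_s+\partial_tJ+O(\eps+|\eps'|)$, locally uniformly in $s$. A point $p\in C$ is a down point of $\Phi^*F$ only if $\partial_s\Phi(p)=\partial_s+v(\Phi(p))$. This is impossible if the prescribed function is small enough. On $Z\setminus C$ nothing has changed.

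Thus $Z\cap\{s\geq1\}$ contains no down points, and Claim~\ref{cl:corr} completes the proof. \qed

\section{Attaching handles}\label{sec:handles}
In this section a \emph{foliation} means an oriented smooth foliation by circles.

\begin{definition}
Let $U$ be an open subset of a manifold $U'$. Write $U\preceq U'$ if the following holds. For every foliation of $U$ and every compact $C\subset U$ there are a foliation of $U'$ and an embedding $U\to U'$ which is the identity on $C$ and maps oriented leaves onto oriented leaves. For compact manifolds, $K\preceq K'$ means $\Int K\preceq\Int K'$.
\end{definition}

This relation is transitive. It clearly holds when $K'$ is $K$ with a collar attached.

\begin{lemma}\label{lm:limit}
If $U_0\preceq U_1\preceq\cdots$, then $U_0\preceq\bigcup U_i$.
\end{lemma}
\begin{proof}
Fix exhaustions of each $U_l$ by compact sets $C_{l,i}$. Start from a foliation of $U_0$. We choose inductively compact sets $C_i\subset U_i$, foliations of $U_{i+1}$, and leaf preserving embeddings $e_i:U_i\to U_{i+1}$ equal to the identity on $C_i$. We require that $C_i$ contains the given set $C$, a neighbourhood of $C_{i-1}$, and the sets $C_{l,i}$ and $e_{i-1}\cdots e_l(C_{l,i})$ for all $l\le i$.

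On each compact set the oriented line fields are eventually constant, so they have a smooth limit on $\bigcup U_i$. For every $l$ the compositions $e_i\cdots e_l$ are eventually constant on each compact subset of $U_l$. Their limit is an embedding which is the identity on $C_l$ and maps leaves onto integral curves of the limit field. Hence all these curves are circles.
\end{proof}

\begin{lemma}\label{lm:round}
If $K'$ is obtained from a compact $n$-manifold $K$ by attaching a round $j$-handle with $j\le n-2$, then $K\preceq K'$.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Otherwise put $L=S^1\times S^{j-1}$ and $q=n-1-j\geq1$. Extend the attaching map to an embedding $L\times\RR^q\to\partial K$. Take a collar over its image which misses the given compact set, with coordinate $r\in[0,\infty)$. Setting $r=e^{-s}$ identifies $Q$ with an open subset of $\Int K$.

Apply Theorem~\ref{th:ext} to a field $F$ that generates the given foliation, and extend $\Phi$ by the identity to $\Int K$. Over $L\times\Int D^q$, the direction of $\Phi^*F$ extends to $r=0$ and has infinite order contact with $\partial_\theta$ there. So it continues smoothly over the handle as $\partial_\theta$. Each leaf of the resulting foliation is a leaf of $\Phi^*F$ or a circle $S^1\times\{\mathrm{pt}\}$. The required embedding is $\Phi^{-1}$.
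\end{proof}

\begin{lemma}\label{lm:handle}
Let $n\geq3$, and let $K'$ be obtained from a compact $n$-manifold $K$ by attaching a $k$-handle, where $k\le n-1$ and $(n,k)\neq(3,1)$. Then $K\preceq K'$.
\end{lemma}
\begin{proof}
Remove from the ball $D^2\times D^1$ a neighbourhood $\nu$ of a small unknotted arc with both ends in $\Int D^2\times\{1\}$. What remains is a solid torus, and putting $\nu$ back amounts to attaching a $2$-handle.

Let $k\geq2$. As a $2$-handle, $D^2\times D^1$ can be attached in three steps. First take the solid torus with a collar of $\partial D^2\times D^1$ removed; this is a round $0$-handle. Then add this collar, which is a round $1$-handle. Finally add $\nu$. Multiplying by $D^{k-2}\times D^{n-k-1}$, we split our $k$-handle into a round $(k-2)$-handle, a round $(k-1)$-handle and a new $k$-handle. The new handle lies as close to $\partial K'$ as we wish.

Split the new handle in the same way, and so on. We obtain manifolds $K=K_0\subset K_1\subset\cdots$ whose interiors exhaust $\Int K'$. By Lemma~\ref{lm:round}, $K_i\preceq K_{i+1}$. Now apply Lemma~\ref{lm:limit}.

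If $k\le1$, then $k\le n-3$. As a $0$-handle, $D^2\times D^1$ is the union of a round $0$-handle and the $2$-handle $\nu$. Multiplying by $D^k\times D^{n-3-k}$, we split our handle into a round $k$-handle and a $(k+2)$-handle. Since $2\le k+2\le n-1$, both have already been treated.
\end{proof}

\subsection{Proof of Theorem~\ref{th:high}}
An open manifold has a proper Morse function that is bounded below and has no local maxima~\cite{Ph}. So it is an increasing union of compact manifolds $\varnothing=K_0\subset K_1\subset\cdots$, each obtained from the previous one by attaching a handle of index at most $n-1$ and a collar. Lemmas~\ref{lm:handle} and~\ref{lm:limit} give a foliation of the union. Any non-singular vector field tangent to it generates a pointwise periodic flow. \qed

\subsection{End of the proof of Theorem~\ref{th:three}}
The ball is covered by Lemma~\ref{lm:handle} with $K=\varnothing$ and $k=0$. By Lemma~\ref{lm:round}, it remains to show that a graph manifold $W$, each of whose components has non-empty boundary, is built from collars and round $0$- and $1$-handles.

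Inserting pieces $T^2\times I$, we may assume that no Seifert piece is glued to itself. We use induction on the number of pieces. Let $P$ be a piece that meets $\partial W$. The closure $W_1$ of $W\setminus P$ has fewer pieces, and each of its components has non-empty boundary.

At least one boundary circle of the base of $P$ corresponds to a component of $\partial W$. Hence this base is obtained by attaching bands to a disjoint union of two kinds of surfaces: collars of the circles that correspond to $\partial W_1$, and discs with at most one exceptional point. The preimage of such a disc is a solid torus, and the preimage of a band is a round $1$-handle. So $W$ is obtained from $W_1$ by adding collars and round $0$- and $1$-handles. \qed

\section{Examples}\label{sec:examples}
We return to flows with singular points. Say that a closed set $\Sigma\subset M$ is \emph{realizable} if it is the set of singular points of a smooth flow on $M$ all of whose other orbits are periodic.

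\begin{corollary}
{\rm1)} In a connected manifold of dimension at least $4$, every non-empty closed set is realizable.

{\rm2)} A non-split link in $S^3$ is realizable if and only if its exterior is a graph manifold.
\end{corollary}
\begin{proof}
A non-empty closed set $\Sigma$ is realizable if and only if every component of $M\setminus\Sigma$ carries a pointwise periodic flow. Indeed, after multiplication by a positive function that decays fast enough towards $\Sigma$, the generator of such a flow extends smoothly by zero. Now 1) follows from Theorem~\ref{th:high}. Statement 2) follows from Theorem~\ref{th:three}, because the exterior of a non-split link is irreducible.
\end{proof}

\begin{example}
Torus knots, their iterated cables and their connected sums are realizable. The figure-eight knot is not. Every smooth circle action on $S^3$ is conjugate to a linear one, so its fixed set cannot be a non-trivial knot. Hence for the non-trivial realizable knots the shift map has zero kernel, although all regular orbits are periodic.
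\end{example}

\begin{example}\label{ex:punct}
Irreducibility cannot be dropped from Theorem~\ref{th:three}. A disc is the union of an annulus and a $2$-handle. Multiplying by $D^1$, we split a $3$-dimensional $1$-handle into a round $1$-handle and a $3$-handle. Omit all $3$-handles and apply Lemmas~\ref{lm:round} and~\ref{lm:handle}. It follows that the interior of \emph{every} compact $3$-manifold carries a pointwise periodic flow after finitely many points are removed; compare~\cite{V89}. For instance, the open handlebody of genus two carries no such flow, but it does once a single point is removed.
\end{example}

\begin{thebibliography}{99}
\bibitem{AFW} M.~Aschenbrenner, S.~Friedl, H.~Wilton, \emph{$3$-manifold groups}, European Mathematical Society, 2015.
\bibitem{As} D.~Asimov, \emph{Round handles and non-singular Morse--Smale flows}, Ann. of Math. \textbf{102} (1975), 41--54.
\bibitem{BGH} P.~Berger, N.~Gourmelon, M.~Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.
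\bibitem{Da} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. \textbf{7} (2003), 933--963.
\bibitem{EMS} R.~Edwards, K.~Millett, D.~Sullivan, \emph{Foliations with all leaves compact}, Topology \textbf{16} (1977), 13--32.
\bibitem{Ep} D.~B.~A.~Epstein, \emph{Periodic flows on three-manifolds}, Ann. of Math. \textbf{95} (1972), 66--82.
\bibitem{EV} D.~B.~A.~Epstein, E.~Vogt, \emph{A counterexample to the periodic orbit conjecture in codimension $3$}, Ann. of Math. \textbf{108} (1978), 539--552.
\bibitem{Gr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{Ho} J.~Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982), 445--461.
\bibitem{JL} A.~Jaikin-Zapirain, D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.
\bibitem{LL} J.~Lott, W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.
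\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{Maks} S.~Maksymenko, \emph{Image of a shift map along the orbits of a flow}, arXiv:0902.2418.
\bibitem{Mo} J.~W.~Morgan, \emph{Non-singular Morse--Smale flows on $3$-dimensional manifolds}, Topology \textbf{18} (1979), 41--53.
\bibitem{Os1} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.
\bibitem{Os2} D.~Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. \textbf{16} (2006), 99--118.
\bibitem{Ph} A.~Phillips, \emph{Submersions of open manifolds}, Topology \textbf{6} (1967), 171--206.
\bibitem{Su} D.~Sullivan, \emph{A counterexample to the periodic orbit conjecture}, Publ. Math. IH\'ES \textbf{46} (1976), 5--14.
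\bibitem{V89} E.~Vogt, \emph{A foliation of $\RR^3$ and other punctured $3$-manifolds by circles}, Publ. Math. IH\'ES \textbf{69} (1989), 215--232.
\bibitem{V93} E.~Vogt, \emph{Existence of foliations of Euclidean spaces with all leaves compact}, Math. Ann. \textbf{296} (1993), 159--178.
\bibitem{V02} E.~Vogt, \emph{Foliations with few non-compact leaves}, arXiv:math/0205036.
\bibitem{We} N.~Weaver, \emph{Pointwise periodic homeomorphisms of continua}, Ann. of Math. \textbf{95} (1972), 83--85.
\end{thebibliography}

\end{document}
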